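\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exa}[thm]{Example}
\newtheorem{qu}[thm]{Question}
\newtheorem{letterthm}{Main Theorem}
\renewcommand{\theletterthm}{}

\newenvironment{pf}{\par\medskip\noindent{\em Proof. }}{\hfill $\square$\par\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\UT}{\mathrm{UT}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}

\title{Residually torsion-free nilpotent 3-manifolds cannot be recognized}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether the fundamental group of a closed hyperbolic 3-manifold is residually torsion-free nilpotent. So a classification problem posed by Wilton has no effective solution. Bi-orderability is undecidable for the same class of groups, as is the property of being residually $p$ for any given odd prime $p$. The manifolds we construct are non-orientable.
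\end{abstract}

A group is \emph{residually torsion-free nilpotent} if each of its non-trivial elements has non-trivial image in some torsion-free nilpotent group. Such a group is \emph{bi-orderable}: it carries a total order invariant under multiplication on both sides. If finitely generated, it is also \emph{residually $p$} for every prime $p$, meaning that its finite $p$-quotients separate its elements. Free groups, and hence residually free groups, are the basic examples. In \cite{wilton}, Wilton classified the closed 3-manifolds with residually free fundamental group. The list is short, and he asked for the next case: which closed 3-manifolds have residually torsion-free nilpotent fundamental group?

Examples are now known to be plentiful. By Agol's theorem \cite{agol}, every closed hyperbolic 3-manifold has a finite cover whose fundamental group embeds in a right-angled Artin group, and so is residually torsion-free nilpotent \cite{dk}. Every compact 3-manifold group is virtually residually $p$ for almost all $p$ \cite{af}. Much less is known about a given manifold, as opposed to its covers. Boyer, Rolfsen and Wiest \cite{brw} determined the bi-orderable fundamental groups in seven of the eight geometries, the exception being hyperbolic geometry. For fibred manifolds, the eigenvalues of the monodromy give a sufficient condition for bi-orderability \cite{pr} and a necessary one \cite{cr}.

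One might expect these questions to be decidable, at least. Fundamental groups of compact 3-manifolds are linear \cite{wise,wy}, and their word, conjugacy and membership problems are solvable \cite{afw}. The Adian--Rabin theorem, which makes such properties unrecognizable among arbitrary finite presentations, relies on an unsolvable word problem and does not apply. We show that the questions are nevertheless undecidable, even for hyperbolic manifolds.

\begin{letterthm}
Let $\mathcal{P}$ be any one of the following properties of groups.
\begin{enumerate}
\item Being residually torsion-free nilpotent.
\item Being bi-orderable.
\item Being residually $p$, for a fixed odd prime $p$.
\end{enumerate}
There is no algorithm that takes a triangulation of a closed hyperbolic 3-manifold $M$ and decides whether $\pi_1(M)$ has $\mathcal{P}$.
\end{letterthm}

Theorem \ref{t:precise} is a more precise statement, which applies to every property that follows from the first and implies the second or third. In corollary \ref{c:single} we find a single closed hyperbolic 3-manifold for which one cannot decide which loops are visible in torsion-free nilpotent quotients. As in \cite{wilton}, manifolds are not assumed to be orientable. Our examples are non-orientable, and we do not know whether the theorem remains true if only orientable inputs are allowed.

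Section \ref{s:groups} provides the tools for proving that a group is residually torsion-free nilpotent. The main one is proposition \ref{p:hnn}: for certain HNN-extensions over cyclic subgroups, it is enough to check the generators of the edge groups. In section \ref{s:machines} we encode a Turing machine in finite lists of elements of free groups. If the machine accepts, the list maps to a single non-trivial element of a torsion-free nilpotent group. If it rejects, no bi-order makes the whole list positive.

Section \ref{s:manifolds} turns these lists into 3-manifolds. We draw the words as disjoint simple curves on a non-orientable surface, at the price of inserting some new letters. We then attach a solid torus along annuli to an interval bundle over that surface, in a way that keeps the new letters under control. The reflection trick makes the result closed and hyperbolic. Section \ref{s:orientable} discusses the orientable case.

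\section{Residually torsion-free nilpotent groups}\label{s:groups}

\subsection{Centralizing letters}

We write $[a,b]=aba^{-1}b^{-1}$, and $F(X)$ for the free group on a set $X$.

\begin{defn}
An element $g$ of a group $G$ \emph{survives} if some homomorphism from $G$ to a torsion-free nilpotent group does not kill $g$.
\end{defn}

Let $\UT_n(R)$ be the group of upper unitriangular matrices over a ring $R$. Call a finite-dimensional representation over $\Q$ \emph{unipotent} if, in some basis, its image lies in $\UT_n(\Q)$. Unipotent representations are closed under extensions, quotients, duals and tensor products. Every finitely generated torsion-free nilpotent group embeds in some $\UT_n(\Z)$ \cite{hall}. So any finite set of surviving elements of a finitely generated group acts non-trivially in a single unipotent representation.

We shall often use the following observation. If $g$ is a non-trivial element of a nilpotent group $P$, then $g$ is non-trivial and \emph{central} in the quotient of $P$ by a suitable term of its upper central series. This quotient is torsion-free if $P$ is \cite{hall}.

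The first lemma is an equivariant form of Magnus's proof that free groups are residually torsion-free nilpotent (see \cite{ls}, section I.10).

\begin{lem}\label{l:letters}
Let $B$ be finitely generated and residually torsion-free nilpotent. Suppose that each of $C_1,\ldots,C_m$ is the fixed subgroup of an endomorphism of $B$. Then
\[
E=\langle B,\tau_1,\ldots,\tau_m\mid [\tau_i,C_i]=1\rangle
\]
is residually torsion-free nilpotent.
\end{lem}
\begin{pf}
We have $E=F(\Omega)\rtimes B$, where $\Omega$ is the disjoint union of the $B$-sets $B/C_i$. Elements with non-trivial image in $B$ survive, so consider $g\in F(\Omega)\smallsetminus 1$. Let $\Omega_0$ be the finite set of letters that occur in $g$.

We claim that there are a unipotent representation $V$ of $B$ and an equivariant map $\phi:\Omega\to V$ that takes the elements of $\Omega_0$ to linearly independent vectors. By taking direct sums we may assume that $\Omega=B/C$, where $C$ is the fixed subgroup of $\alpha$. Given $\rho:B\to\UT_n(\Q)$, let $B$ act on the space $U$ of $n\times n$ matrices by
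\[
b\cdot u=\rho(b)\,u\,\rho(\alpha(b))^{-1}.
\]
This representation is unipotent, and $bC\mapsto\rho(b\alpha(b)^{-1})$ is an equivariant map $\Omega\to U$. Distinct cosets $bC$ give distinct elements $b\alpha(b)^{-1}$, so for suitable $\rho$ the map is injective on $\Omega_0$. Now compose with $u\mapsto(1,u,u^{\otimes2},\ldots,u^{\otimes|\Omega_0|})$. By polynomial interpolation, the images of the elements of $\Omega_0$ are linearly independent. This proves the claim.

Let $T$ be the tensor algebra of $V$, truncated above degree $d$. Let $B$ act on $T$ by algebra automorphisms, and let $\omega\in\Omega$ act by left multiplication by $1+\phi(\omega)$. This defines a representation of $E$. It preserves the filtration by degree, and on each quotient $V^{\otimes j}$ the group $F(\Omega)$ acts trivially and $B$ acts unipotently. So the representation is unipotent. Since the Magnus expansion of $F(\Omega_0)$ is injective, $g$ acts non-trivially when $d$ is large.
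\end{pf}

Centralizers of elements are fixed subgroups, and so are retracts.

\begin{exa}\label{e:free product}
Take $m=1$ and $C_1=1$. Then $B*\Z$, and hence its subgroup $B*B$, is residually torsion-free nilpotent.
\end{exa}

\subsection{HNN-extensions over cyclic subgroups}

We need a way to make elements conjugate without leaving the class of torsion-free nilpotent groups. The next lemma is a polynomial version of a familiar trick with unrestricted wreath products (cf.\ \cite{nn}).

\begin{lem}\label{l:wreath}
Let $P=\UT_k(\Q)$. For each $n$, the group $\UT_n(\Q)\times P$ embeds in a torsion-free, locally nilpotent group $\Gamma$ in which $(a,\zeta)$ is conjugate to $(1,\zeta)$ whenever $\zeta\neq1$.
\end{lem}
\begin{pf}
Let $R$ be the ring of polynomial functions on $P$, and let $R_d$ consist of those of degree at most $d$ in the matrix entries. The group $P$ acts on $R$ by $(\zeta\cdot h)(x)=h(x\zeta)$. The representation $R_1$ is unipotent, and hence so is each $R_d$. Set
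\[
\Gamma=\UT_n(R)\rtimes P.
\]
The constant matrices provide the subgroup $\UT_n(\Q)\times P$.

Each finite subset of $\Gamma$ lies, for some $d\geq1$, in the subgroup of those $(a,\zeta)$ with $a_{ij}\in R_{d(j-i)}$ for all $i<j$. This subgroup acts by $r\mapsto a(\zeta\cdot r)$ on the column vectors $r$ with $r_i\in R_{d(n+1-i)}$. The action is faithful, since constant vectors detect $a$ and linear ones then detect $\zeta$. Filtering by the position of the last non-zero coordinate shows that it is unipotent. So $\Gamma$ is torsion-free and locally nilpotent.

Given $\zeta\neq1$, choose $i<j$ with $\zeta_{ij}\neq0$ and $j-i$ minimal. The function $h(x)=x_{ij}/\zeta_{ij}$ satisfies $\zeta\cdot h=h+1$. For $a\in\UT_n(\Q)$, let $s=\exp(h\log a)\in\UT_n(R)$. Then $\zeta\cdot s=sa$, and so
\[
s\,(a,\zeta)\,s^{-1}=(sa(\zeta\cdot s)^{-1},\zeta)=(1,\zeta),
\]
as required.
\end{pf}

A condition like the one below appears in the characterization of parafree HNN-extensions by Jaikin-Zapirain and Morales \cite{jm}.

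\begin{prop}\label{p:hnn}
Let $A$ be finitely generated and residually torsion-free nilpotent. Let $u_1,v_1,\ldots,u_m,v_m$ be non-trivial elements of $A$, each of which generates its own centralizer. Then
\[
G=\langle A,t_1,\ldots,t_m\mid t_iu_it_i^{-1}=v_i\rangle
\]
is residually torsion-free nilpotent if and only if every $u_i$ survives in $G$.
\end{prop}
\begin{pf}
Necessity is clear. For the converse, choose $f:G\to\UT_k(\Q)$ that kills no $u_i$. Given any $\rho:A\to\UT_n(\Q)$, consider $(\rho,f):A\to\Gamma$, with $\Gamma$ as in lemma \ref{l:wreath}. The images of $u_i$ and $v_i$ are conjugate to $(1,f(u_i))$ and $(1,f(v_i))$ respectively, and hence to each other. So $(\rho,f)$ extends to a homomorphism $G\to\Gamma$, whose image is torsion-free and nilpotent. As $\rho$ was arbitrary, every non-trivial element of $A$ survives in $G$.

Let $B$ be the largest residually torsion-free nilpotent quotient of $G$. We have shown that $A$ embeds in $B$. Let $s_i\in B$ be the image of $t_i$, let $C_i$ be the centralizer of $v_i$ in $B$, and form the group $E$ of lemma \ref{l:letters}. The assignment $t_i\mapsto\tau_is_i$ extends the inclusion of $A$ to a homomorphism $G\to E$. For $a\in A$ we have
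\[
s_ias_i^{-1}\in C_i\iff a\in\langle u_i\rangle
\qquad\text{and}\qquad
a\in C_i\iff a\in\langle v_i\rangle .
\]
Therefore reduced words in the HNN-extension $G$ go to reduced words in the HNN-extension $E$. By Britton's Lemma, $G$ embeds in $E$, which is residually torsion-free nilpotent.
\end{pf}

\subsection{Reflection groups}

The groups in this subsection are those produced by the reflection trick. Let $L$ be a finite flag simplicial complex with vertex set $V$. Let $\tilde L\to L$ be a covering, not necessarily connected, on which a group $G$ acts by deck transformations, simply transitively on each fibre. Write $\bar v$ for the image in $V$ of a vertex $v$ of $\tilde L$.

Let $W$ be the right-angled Coxeter group with a generator $s_v$ for each vertex of $\tilde L$, adjacent generators commuting. Let $K$ be the kernel of the map $W\to(\Z/2)^V$ that sends $s_v$ to the basis element $\epsilon_{\bar v}$. The group $G$ acts on $W$ and preserves $K$.

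\begin{prop}\label{p:coxeter}
If $G$ is finitely generated and residually torsion-free nilpotent then so is $K\rtimes G$.
\end{prop}

The proof uses the embedding of Davis and Januszkiewicz \cite{dj}, and the method of building graph products along retracts (cf.\ \cite{hw}).

\begin{pf}
The group $K\rtimes G$ has finite index in the finitely generated group $W\rtimes G$. Let $A(\tilde L)$ be the right-angled Artin group on $\tilde L$, with generators $a_v$. Let $\epsilon_{\bar v}$ act on it by inverting the generators that lie over $\bar v$ and fixing the rest. Then $s_v\mapsto a_v\epsilon_{\bar v}$ defines a $G$-equivariant homomorphism
\[
W\to A(\tilde L)\rtimes(\Z/2)^V.
\]
The image of $s_{v_1}\cdots s_{v_r}$ has first coordinate $a_{v_1}^{\pm1}\cdots a_{v_r}^{\pm1}$. In a shortest word for an element of $W$, no two occurrences of a letter are separated only by letters that commute with it. A non-empty word with this property is non-trivial in $A(\tilde L)$. So the homomorphism is injective, and $K\rtimes G$ embeds in $A(\tilde L)\rtimes G$.

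Order $V$, let $\tilde L_j$ be the full subcomplex of $\tilde L$ on the vertices that lie over the first $j$ elements of $V$, and let $E_j=A(\tilde L_j)\rtimes G$. These groups are finitely generated. We show by induction that they are residually torsion-free nilpotent, starting from $E_0=G$.

Fix a lift $v$ of the $j$th vertex. Let $C\subset E_{j-1}$ be generated by the $a_u$ with $u\in\tilde L_{j-1}$ adjacent to $v$. The lifts of $\bar v$ form a free $G$-orbit and no two are adjacent, so
\[
E_j=\langle E_{j-1},a_v\mid[a_v,C]=1\rangle .
\]
By lemma \ref{l:letters}, it is enough to retract $E_{j-1}$ onto $C$. Kill $G$, and kill $a_u$ if $\bar u$ is not adjacent to $\bar v$. Otherwise send $a_u$ to $a_{u'}$, where $u'$ is the lift of $\bar u$ adjacent to $v$. This rule is constant on $G$-orbits. Suppose that $u_1$ and $u_2$ are adjacent and that neither generator is killed. Since $L$ is flag, $\bar u_1,\bar u_2,\bar v$ span a triangle. This triangle lifts, so $u_1'$ and $u_2'$ are adjacent. Thus all the relations are preserved, and we have the required retraction.
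\end{pf}

\section{Turing machines}\label{s:machines}

\subsection{A group that follows a computation}

Two disjoint sets of natural numbers are \emph{recursively inseparable} if no recursive set contains one and misses the other. There are recursively enumerable sets $\cA$ and $\cB$ with this property (see \cite{rogers}, section 7.7). Fix such a pair. Fix also a deterministic Turing machine which, on input $n$, halts in a state $q_+$ if $n\in\cA$ and halts in a different state $q_-$ if $n\in\cB$.

\begin{prop}\label{p:machine}
There are a finitely presented group $H$ and a computable sequence of words $w_n$ in its generators such that $w_n$ survives in $H$ if $n\in\cA$, and $w_n=1$ in $H$ if $n\in\cB$.
\end{prop}

Results of this kind go back to Gurevich \cite{gurevich} for semigroups and to Kharlampovich \cite{kharlampovich} for nilpotent groups. We give a short proof of the form we need. It passes from semigroups to groups by means of the Steinberg relations, much as in \cite{km}.

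Fix a finite alphabet, and let indices range over $\{1,\ldots,5\}$. Let $H_0$ be generated by symbols $x_{ij}(u)$, where $i\neq j$ and $u$ is a word of length one or two, subject to
\begin{align}
[x_{ij}(u),x_{jk}(v)]&=x_{ik}(uv) &&(i,j,k\text{ distinct}),\label{eq:one}\\
[x_{ij}(u),x_{kl}(v)]&=1 &&(j\neq k,\ i\neq l),\label{eq:two}
\end{align}
for all \emph{letters} $u$ and $v$.

\begin{lem}\label{l:steinberg}
One can define $x_{ij}(u)\in H_0$ for every non-empty word $u$, effectively, so that \eqref{eq:one} and \eqref{eq:two} hold for all non-empty words $u$ and $v$.
\end{lem}
\begin{pf}
Suppose that the elements are defined for words of length at most $m$, where $m\geq2$, and that \eqref{eq:one} holds when $|uv|\leq m$. Then \eqref{eq:two} holds for $|u|,|v|\leq m$, by induction on $|u|+|v|$. Indeed, by symmetry we may suppose that $u=u'u''$ with both factors non-empty. Choose $r\notin\{i,j,k,l\}$. Then $x_{ij}(u)=[x_{ir}(u'),x_{rj}(u'')]$, and both entries commute with $x_{kl}(v)$.

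Now write a word $u$ of length $m+1$ as $u_1u_2u_3$, with non-empty factors. For distinct $i,r,s,j$, let
\[
a=x_{ir}(u_1),\qquad b=x_{rs}(u_2),\qquad c=x_{sj}(u_3).
\]
Then $a$ commutes with $c$, while $[b,c]=x_{rj}(u_2u_3)$ commutes with $c$ and with $[a,b]=x_{is}(u_1u_2)$. Therefore
\[
a[b,c]a^{-1}=[[a,b]b,c]=[[a,b],c]\,[b,c],
\]
so $[a,[b,c]]=[[a,b],c]$. This says that the commutator $[x_{ir}(u'),x_{rj}(u'')]$, where $u=u'u''$, is unchanged if we alter both the factorization and the index $r$. There are at least two factorizations and three choices of $r$, so it depends on neither. Define $x_{ij}(u)$ to be this commutator.
\end{pf}

We describe the machine by a rewriting system, following Post \cite{post}. A \emph{configuration} is a word $\triangleright\,u\,q\,v\,\triangleleft$, where $q$ is a state and $u$ and $v$ are words in the tape letters. The steps of the machine, including those that add a blank square, are given by finitely many rules $\ell\to\ell'$ with non-empty sides. Applying a rule to a configuration, forwards or backwards, gives a configuration. A configuration admits at most one forward step, and none if its state is $q_+$ or $q_-$. Let $e_n$ be the initial configuration on input $n$.

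\par\medskip\noindent{\em Proof of proposition \ref{p:machine}. }%
Add to the alphabet a letter $\theta$, to serve as a clock. Call two words \emph{equivalent} if they are equal in the semigroup with relations
\[
\ell=\ell'\theta\quad\text{for each rule }\ell\to\ell',\qquad a\theta=\theta a\quad\text{for each letter }a.
\]
Let $H$ be the quotient of $H_0$ in which $x_{ij}(u)=x_{ij}(v)$ for each of these relations $u=v$, and $x_{ij}(q_-)=1$, for all $i\neq j$. By lemma \ref{l:steinberg}, the element $x_{ij}(u)$ of $H$ depends only on the equivalence class of $u$, and is trivial if $u$ contains $q_-$. Let $w_n=x_{12}(e_n)$. If $n\in\cB$ then $e_n$ is equivalent to a word that contains $q_-$, so $w_n=1$.

Suppose that $n\in\cA$, and that the machine reaches its final configuration after $T$ steps. Let $u$ be equivalent to $e_n$, and let $d$ be the number of occurrences of $\theta$ in $u$. Deleting these leaves a configuration that reaches the same final configuration in exactly $T-d$ steps. (This is true of $e_n$, and by determinism it is preserved when a relation is applied in either direction.) Each configuration has finitely many predecessors, so only finitely many words are equivalent to $e_n$. None of them contains $q_-$.

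Take the rational semigroup algebra, without unit, of our semigroup. The classes of words that are not subwords of any word equivalent to $e_n$ span an ideal. The quotient $J$ is a nilpotent algebra in which $q_-=0$ and $e_n\neq0$. So $1+M_5(J)$ is a torsion-free nilpotent group. Sending $x_{ij}(u)$ to the elementary matrix $1+uE_{ij}$ defines a homomorphism $H\to1+M_5(J)$ that does not kill $w_n$.
\hfill $\square$\par\medskip

\subsection{Lists of words}

Next we replace the relations of $H$ by conditions that can be imposed by making elements conjugate. Recall that the convex subgroups of a bi-ordered group are nested. For $g\neq1$, let $D(g)$ be the smallest convex subgroup that contains $g$ and let $C(g)$ be the largest that does not. Then $C(g)$ is normal in $D(g)$ with abelian quotient, by H\"older's theorem (see \cite{mr}, chapter 1). Every element of $D(g)\smallsetminus C(g)$ determines the same two subgroups.

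\begin{prop}\label{p:lists}
Given $n$, one can compute a finite set $X$ and a finite list of elements $g_1,\ldots,g_m\in F(X)$ with the following properties.
\begin{enumerate}
\item If $n\in\cA$ then some homomorphism from $F(X)$ onto a torsion-free nilpotent group sends all the $g_i$ to the same non-trivial central element.
\item If $n\in\cB$ then any homomorphism that sends all the $g_i$ to the same element kills them.
\item If $n\in\cB$ then no bi-order on $F(X)$ makes all the $g_i$ positive.
\end{enumerate}
\end{prop}
\begin{pf}
Let $S$ be the generating set of $H$ and write $w=w_n$. Let $\cR\subset F(S)$ consist of the relators of $H$ and the commutators $[s,w]$ for $s\in S$. Let $S'$, $w'$ and $\cR'$ be a second copy of these data. Set $X=S\sqcup S'$ and $\eta=[w,w']$. The list consists of
\[
\eta\qquad\text{and}\qquad\eta r^{\pm1}\quad(r\in\cR\cup\cR').
\]

If $n\in\cA$ then $H$ has a torsion-free nilpotent quotient $P$ in which $w$ is non-trivial and central. The map $F(X)\to P*P$ kills $\cR\cup\cR'$ but not $\eta$. By example \ref{e:free product}, $\eta$ is non-trivial and central in some torsion-free nilpotent quotient of $P*P$. This proves 1.

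Now let $n\in\cB$, so that $w$ lies in the normal closure of $\cR$ in $F(S)$. A homomorphism that is constant on the list kills $\cR$, hence $w$, and hence $\eta$. This proves 2.

Finally, suppose that a bi-order makes the list positive. Then $\eta>1$, so $w$ and $w'$ are non-trivial. By symmetry we may assume that $w'\in D(w)$, and then $\eta\in C(w)$. For each $r\in\cR$ we have $\eta^{-1}<r<\eta$, so $r\in C(w)$. In particular $sws^{-1}\in C(w)w$ for $s\in S$, and therefore
\[
sC(w)s^{-1}=C(sws^{-1})=C(w).
\]
So $C(w)$ contains $\cR$ and is normalized by $F(S)$. It follows that $w\in C(w)$, which is absurd.
\end{pf}

\section{3-manifolds}\label{s:manifolds}

\subsection{Curves on a non-orientable surface}

A list of words is rarely represented by disjoint simple curves on a surface. We shall remove the crossings using half-twisted bands. The underlying idea is known: it is the reason that every finitely presented group is the fundamental group of a 3-dimensional space whose only singularities are cones on projective planes, a fact due to Quinn (see \cite{hm}, and also \cite{pp}). For us it matters that every new band is crossed in one direction only.

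Our surfaces are built by attaching bands to a disc $D$. Once each band is given a direction, the fundamental group is free on the set of bands, and a closed curve spells a word.

\begin{lem}\label{l:curves}
Let $g_1,\ldots,g_m$ be non-empty words in $X^{\pm1}$ and let $q$ be a positive integer. One can construct a surface from a disc, an untwisted band for each $x\in X$, and a half-twisted band for each element $y$ of a finite set $Y$, together with disjoint simple closed curves that spell words $u_1,\ldots,u_m$, such that the following hold.
\begin{enumerate}
\item The two ends of each half-twisted band are consecutive on $\partial D$.
\item The word $u_i$ is obtained from $g_i$ by inserting $k$ letters of $Y$, all with exponent $+1$. Here $k$ is a multiple of $q$ that does not depend on $i$.
\item For each $i$, some letter of $Y$ occurs exactly once in $u_i$ and does not occur in any other $u_j$.
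\end{enumerate}
\end{lem}
\begin{pf}
Think of $D$ as a roundabout and of the untwisted bands as two-way roads. For each occurrence of a letter $x^{\pm1}$ in the list, draw an arc along the band $x$, directed according to the exponent. Make the arcs parallel and disjoint, and let each keep to the right-hand half of its band. Travelling anticlockwise along $\partial D$, at each end of a band we then meet first the arcs that leave $D$ and afterwards those that enter $D$.

We have to join the head of each arc to the tail of the arc for the cyclically next letter. We use strands that run anticlockwise in a collar of $\partial D$. Near an end of a band, place outermost the strands that are due to leave there, in the order in which they must peel off. The entering strands then join on the outside, and all other strands pass by on the inside, in any order. This requires no crossings.

In the gap between two consecutive ends, we now have a family of parallel strands that arrive in one order and must be delivered in another. Attach a half-twisted band $y$ with both ends in the gap, directed anticlockwise, and divert the outermost $j$ strands through it. This reverses the order of those $j$ strands, and inserts the letter $y$ into each. Reversals of initial segments generate the symmetric group. So a sequence of such bands, placed one after another, achieves any required reordering. Doing this in every gap gives disjoint simple closed curves.

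It remains to adjust the numbers of inserted letters. For each $i$, choose a strand of the $i$th curve in some gap. Insert a reversal that brings it to the outside, followed by the same reversal again to restore the order. Between these two, we may divert the chosen strand alone through any positive number of further half-twisted bands, without affecting the other curves. Choose these numbers so that all the curves receive the same total $k$, a multiple of $q$. This gives 2 and 3.
\end{pf}

\subsection{Gluing along annuli}

The manifolds below resemble those in the final section of \cite{wilton}, which are made by gluing interval bundles along annuli.

\begin{prop}\label{p:boundary}
Let $g_1,\ldots,g_m\in F(X)$ and let $p$ be a prime. One can construct a compact, connected, aspherical 3-manifold $N$ with non-empty boundary, an inclusion of $F(X)$ in $G=\pi_1(N)$, a non-trivial element $c\in G$ and a positive multiple $k$ of $p$, with the following properties.
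\begin{enumerate}
\item The group $G$ does not contain $\Z^2$.
\item If $c$ survives then $G$ is residually torsion-free nilpotent.
\item If $G$ is bi-orderable then some bi-order on $G$ makes all the $g_i$ positive.
\item Let $\zeta$ be a central element of a group $P$ with no elements of order two. A homomorphism $f:F(X)\to P$ extends to $G$ with $c\mapsto\zeta$ if and only if $f(g_i)=\zeta^{k+1}$ for all $i$.
\end{enumerate}
\end{prop}
\begin{pf}
Represent the $g_i$ by non-empty words, not necessarily reduced, and apply lemma \ref{l:curves} with $q=2p$. For each $y\in Y$ attach one more untwisted band $z_y$, whose two ends come immediately after those of $y$. Call the resulting surface $\Sigma$. Its fundamental group $F$ is free on $X$, $Y$ and the $z_y$.

A chord of $D$ around the four ends of $y$ and $z_y$ cuts off a M\"obius band with a hole. Its two boundary curves spell $z_y$ and $y^2z_y$. These subsurfaces are disjoint for different $y$. So on the boundary of $\Sigma\times[0,1]$ we have the disjoint, directed, simple closed curves
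\[
u_i\ \text{ on }\Sigma\times\{1\},\qquad z_y\ \text{ and }\ (y^2z_y)^{-1}\ \text{ on }\Sigma\times\{0\}.
\]
Rename them $c_0,\ldots,c_l$. Each passes through an even number of half-twisted bands, and so has an annular neighbourhood. Take a solid torus with $l+1$ disjoint longitudinal annuli on its boundary, coherently directed, and glue them to these neighbourhoods, matching the directed core curves.

The result is a compact 3-manifold $N$ with non-empty boundary. It is aspherical, since it is a graph of aspherical spaces with $\pi_1$-injective edge spaces, and
\[
G=\langle F,t_1,\ldots,t_l\mid t_jc_jt_j^{-1}=c_0\rangle .
\]
Let $c=c_0$. By lemma \ref{l:curves}(3), the classes of the $c_j$ in the abelianization of $F$ are primitive, and no two agree up to sign. So the $c_j$ generate pairwise non-conjugate maximal cyclic subgroups of $F$. Assertion 2 now follows from proposition \ref{p:hnn}.

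Consider the Bass--Serre tree dual to the annuli. Maximal cyclic subgroups of $F$ are malnormal. So at a vertex that corresponds to $\Sigma\times[0,1]$, the stabilizers of distinct edges intersect trivially, and no non-trivial element of $G$ fixes a path of length three. A copy of $\Z^2$ would either fix a vertex, which is impossible as the vertex groups are free, or contain a non-trivial element that fixes a line. This proves 1.

Suppose that $G$ is bi-ordered. The $c_j$ are conjugate, so after reversing the order if necessary they are all positive. From $z_y>1$ and $y^2z_y<1$ we deduce that $y<1$. Deleting a negative letter from a word increases its value, so $g_i>u_i>1$. This proves 3.

Finally, suppose that $f:G\to P$ sends $c$ to the central element $\zeta$. Then $f(c_j)=\zeta$ for all $j$. So $f(z_y)=\zeta$ and $(f(y)\zeta)^2=1$, whence $f(y)=\zeta^{-1}$. Thus $\zeta=f(u_i)=f(g_i)\zeta^{-k}$. Conversely, if $f(g_i)=\zeta^{k+1}$ for all $i$ then we can extend $f$ by $y\mapsto\zeta^{-1}$, $z_y\mapsto\zeta$ and $t_j\mapsto1$. This proves 4.
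\end{pf}

\subsection{Closed hyperbolic manifolds}

We close up $N$ using the reflection trick of Thurston and Davis, in the form given in section 11.1 of \cite{davis}. Let $N$ be a compact, connected, aspherical 3-manifold with fundamental group $G$, and let $L$ be a flag triangulation of $\partial N\neq\emptyset$ with vertex set $V$. Form
\[
M=\big((\Z/2)^V\times N\big)/\!\sim,
\]
where $(\epsilon,x)\sim(\epsilon\epsilon_v,x)$ whenever $x$ lies in the 2-cell dual to $v$. Then $M$ is a closed aspherical 3-manifold. Moreover $\pi_1(M)=K\rtimes G$, in the notation of proposition \ref{p:coxeter}, where $\tilde L$ is the lift of $L$ to the boundary of the universal cover of $N$.

\begin{prop}\label{p:closed}
Let $N$ be as above, and suppose that $G$ does not contain $\Z^2$. From a triangulation of $N$ one can construct a triangulation of a closed hyperbolic 3-manifold $M$ such that $G$ is a retract of $\pi_1(M)$, and $\pi_1(M)$ is residually torsion-free nilpotent if $G$ is.
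\end{prop}
\begin{pf}
Every triangulated surface has an explicit subdivision that is flag and in which every cycle of length four has a diagonal \cite{ps}. Let $L$ be such a subdivision of $\partial N$ and construct $M$ as above. Then $G$ is a retract of $\pi_1(M)=K\rtimes G$, and the last assertion is proposition \ref{p:coxeter}.

By geometrization, a closed aspherical 3-manifold is hyperbolic if its fundamental group does not contain $\Z^2$. (In our application $M$ is non-orientable and hence Haken, so Thurston's theorem \cite{thurston} applies.) Suppose that $Z\cong\Z^2$ is a subgroup of $W\rtimes G$. It does not embed in $G$, so it contains a non-trivial element $a\in W$.

For a set $U$ of vertices of $\tilde L$, let $W_U$ be the subgroup generated by the corresponding $s_v$, and let $\rho_U:W\to W_U$ be the retraction that kills the other generators. Then $a$ is conjugate into $W_U$ if and only if it is conjugate to $\rho_U(a)$. Since $\rho_U\rho_{U'}=\rho_{U\cap U'}$, there is a smallest such $U$. It is finite and non-empty, and depends only on the conjugacy class of $a$ in $W$.

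Every element of $Z$ commutes with $a$, so its image in $G$ preserves this conjugacy class and hence preserves $U$. But $G$ is torsion-free and acts freely on the vertices. So $Z\subset W$, and indeed $Z\subset W_{U'}$ for some finite $U'$.

A cycle of length four in $\tilde L$ projects to one in $L$. This bounds two triangles, which lift, so the original cycle has a diagonal. By Moussong's theorem (\cite{davis}, section 12.6), $W_{U'}$ is therefore word-hyperbolic, and cannot contain $Z$.
\end{pf}

\subsection{Conclusion}

We can now assemble the pieces.

\begin{thm}\label{t:precise}
Let $p$ be an odd prime. There is a computable sequence of triangulated closed hyperbolic 3-manifolds $M_n$ with the following properties.
\begin{enumerate}
\item If $n\in\cA$ then $\pi_1(M_n)$ is residually torsion-free nilpotent.
\item If $n\in\cB$ then $\pi_1(M_n)$ is neither bi-orderable nor residually $p$.
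\end{enumerate}
\end{thm}
\begin{pf}
Given $n$, compute the list $g_1,\ldots,g_m$ of proposition \ref{p:lists}. Construct $N$, $G$, $c$ and $k$ by proposition \ref{p:boundary}, and then $M_n$ by proposition \ref{p:closed}. Each step is an explicit combinatorial construction.

Let $n\in\cA$. By proposition \ref{p:lists}(1), there is a homomorphism $f:F(X)\to\UT_d(\Q)$ that sends all the $g_i$ to one non-trivial element $\xi$, central in the image. Let
\[
\zeta=\exp\Big(\frac{\log\xi}{k+1}\Big).
\]
This is a non-trivial unitriangular matrix. It is a polynomial in $\xi$, so it commutes with the image of $f$. By proposition \ref{p:boundary}(4), $f$ extends to a homomorphism $G\to\UT_d(\Q)$ that sends $c$ to $\zeta$. So $c$ survives. By propositions \ref{p:boundary}(2) and \ref{p:closed}, both $G$ and $\pi_1(M_n)$ are residually torsion-free nilpotent.

Let $n\in\cB$. By propositions \ref{p:lists}(3) and \ref{p:boundary}(3), $G$ is not bi-orderable. If $G$ were residually $p$, it would have a finite $p$-quotient in which the image $\zeta$ of $c$ is non-trivial and central. Since $p$ is odd, proposition \ref{p:boundary}(4) shows that every $g_i$ maps to $\zeta^{k+1}$. Then $\zeta^{k+1}=1$ by proposition \ref{p:lists}(2). This is impossible, because $k+1$ is prime to $p$. Both properties pass to subgroups, so $\pi_1(M_n)$ has neither.
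\end{pf}

The main theorem follows. For each of the three properties $\mathcal{P}$, the set of $n$ for which $\pi_1(M_n)$ has $\mathcal{P}$ contains $\cA$ and misses $\cB$, and so is not recursive.

The same construction gives an undecidable problem about one fixed manifold.

\begin{cor}\label{c:single}
There is a closed hyperbolic 3-manifold $M$ such that no algorithm decides whether a given element of $\pi_1(M)$ survives.
\end{cor}
\begin{pf}
Let $X$ be the generating set of the group $H$ of proposition \ref{p:machine}. Apply propositions \ref{p:boundary} and \ref{p:closed} to the list that consists of the relators of $H$ and the identity element.

If $c$ survived in $G$, it would have non-trivial central image $\zeta$ in a torsion-free nilpotent quotient. Since the identity is on the list, proposition \ref{p:boundary}(4) would give $\zeta^{k+1}=1$. So $c$ does not survive. Now apply proposition \ref{p:boundary}(4) with $\zeta=1$. It shows that a homomorphism from $F(X)$ to a torsion-free nilpotent group extends to $G$ exactly when it factors through $H$. As $G$ is a retract of $\pi_1(M)$, the element $w_n$ survives in $\pi_1(M)$ if $n\in\cA$ and does not if $n\in\cB$.
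\end{pf}

The contrast with residual freeness is already visible in the manifolds $N$. Their groups are HNN-extensions of free groups over cyclic subgroups, close relatives of the amalgams in the question of Potyagailo and Sela recorded at the end of \cite{wilton}. Groves and Wilton \cite{gw} showed that full residual freeness can be decided from a finite presentation and a solution to the word problem, so it is decidable for these groups. Proposition \ref{p:hnn} characterizes those that are residually torsion-free nilpotent, but the proof of theorem \ref{t:precise} shows that no algorithm can check the condition.

\section{Orientable manifolds}\label{s:orientable}

Non-orientability enters in lemma \ref{l:curves}. A half-twisted band reorders strands at the cost of a single new generator $y$, which is then controlled by disjoint curves on the other side of the interval bundle. To reorder strands on an orientable surface one would add a handle. A handle brings two new generators, which intersect, and disjoint curves cannot control them both. Nor can we simply pass to orientation covers, since a subgroup of index two may be residually torsion-free nilpotent when the whole group is not.

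\begin{qu}
Can one decide whether the fundamental group of a closed orientable 3-manifold, or of a link complement in $S^3$, is residually torsion-free nilpotent? Can one decide whether it is bi-orderable?
\end{qu}

The prime 2 is excluded for a related reason. The curves that control $y$ only determine its square, and in a 2-group this does not determine $y$. So our argument leaves open the following question, even for non-orientable manifolds.

\begin{qu}
Can one decide whether the fundamental group of a closed 3-manifold is residually 2, or whether it is residually nilpotent?
\end{qu}

\end{document}
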